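# The smooth phase of KPZ growth in three and more dimensions, without the Cole–Hopf transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study lattice growth models in dimension $d\ge3$ with a general monotone growth rule. The rule need not be convex or symmetric, and no invariant measure is assumed. For small fixed noise we prove that the height fluctuations stay bounded, that the surface converges to a stationary solution, that the characteristics are diffusive, and that the large-scale fluctuations solve the Edwards–Wilkinson equation. The proof applies Kupiainen's Wilsonian approach to stochastic PDEs at large scales.

## 1. Introduction

### 1.1 The result

Let $d\ge3$, and let $A\subset\{-1,0,1\}^d$ contain $0,e_1,\dots,e_d$. Let $G\in C^2(\mathbb R^A)$ satisfy, for some $\Lambda>0$ and all constants $k$,
$$
G(u+k)=G(u)+k,\qquad \partial_aG>0,\qquad |\partial_a\partial_bG|\le\Lambda\,\partial_aG\,\partial_bG\quad(a\ne b).\tag{1.1}
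$$
Let $\zeta_t(x)=\chi(\xi_t(x))$, where the $\xi_t(x)$, $(t,x)\in\mathbb Z\times\mathbb Z^d$, are independent standard Gaussians and $\chi$ is nonconstant and 1-Lipschitz. This covers Gaussian and uniform noise. The model is
$$
h_t(x)=G\big((h_{t-1}(x+a))_{a\in A}\big)+\varepsilon\zeta_t(x).\tag{1.2}
$$

The last condition in (1.1) holds whenever $G$ has bounded Hessian and $\inf\partial_aG>0$ for each $a$. The class therefore contains the discrete KPZ equations
$$
h_t-h_{t-1}=\nu\Delta h_{t-1}+F(\nabla h_{t-1})+\varepsilon\zeta_t .
$$
Here $\nabla$ is the centred difference, $0<\nu<1/2d$, and $F\in C^2$ has bounded Hessian and $\sup|\partial_iF|<2\nu$. One may take the normal-growth term $F(p)=\lambda\sqrt{1+|p|^2}$ with $|\lambda|<2\nu$, or let $F$ be any quadratic form near $0$, definite or not. The class also contains the directed polymer, $G(u)=\Lambda^{-1}\log\sum_ae^{\Lambda u_a}$.

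Write $h^s$ for the solution with $h^s_s\equiv0$, put $h=h^0$, and let a bar denote subtraction of the mean. Every solution $g$ has a *backward chain* $X$, which jumps from $(t,x)$ to $(t-1,x+a)$ with probability $\partial_aG(g_{t-1}(x+\cdot))$. This is the lattice version of the generalized directed polymer of Bakhtin and Khanin [1].

**Theorem.** *There are $\varepsilon_0,c,C>0$, depending on $G$ and $\chi$, with the following property. For every $0<\varepsilon\le\varepsilon_0$ there exist $\mathfrak c\in\mathbb R$, $v\in\mathbb R^d$, a positive definite matrix $\Sigma$ and $\sigma>0$ such that:*

1. *(Bounded fluctuations.) $\sup_t\operatorname{Var}h_t(0)\le C\varepsilon^2$ and $\sup_t\mathbb E\exp(\Lambda|\bar h_t(0)|)\le C$.*

2. *(One force, one solution.) The limit $H_t(x)=\lim_{s\to-\infty}\bar h^s_t(x)$ exists almost surely. It is stationary in space and time, and $H_t+\mathfrak ct$ solves (1.2) for all $t\in\mathbb Z$. Almost surely, every sequence of solutions $g^{(n)}$ on $\{t\ge-n\}$ with $\operatorname{osc}_{|x|\le4n}g^{(n)}_{-n}\le c\log n$ satisfies*
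$$g^{(n)}_t(x)-g_t^{(n)}(0)\to H_t(x)-H_t(0)\quad\text{for all }t,x.$$

3. *(Diffusivity.) For almost every noise, the law of $(X_{-n}-nv)/\sqrt n$ under the backward chain of $h^{-n}$ started at $(0,0)$ converges to $\mathcal N(0,\Sigma)$.*

4. *(Edwards–Wilkinson limit.) Jointly for finitely many $\theta>0$ and $\varphi\in C_c^\infty(\mathbb R^d)$,*
$$
N^{-\frac{d+2}4}\sum_x\varphi\Big(\frac{x+\lfloor\theta N\rfloor v}{\sqrt N}\Big)\,\bar h_{\lfloor\theta N\rfloor}(x)\ \Longrightarrow\ \langle U_\theta,\varphi\rangle ,
$$
*where $\partial_\theta U=\frac12\nabla\!\cdot\Sigma\nabla U+\sigma\dot W$, $U_0=0$, and $\dot W$ is space-time white noise.*

Replacing $G(u)$ by $G((u_a+\varrho\cdot a)_a)$ gives the same statements for every slope $\varrho\in\mathbb R^d$, with constants depending on $\varrho$.

### 1.2 What was known

The renormalization group analysis of Kardar, Parisi and Zhang [13] predicts that for $d\ge3$ and weak noise the nonlinearity is irrelevant, whatever its form. Existing proofs use one of two special structures.

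*The Cole–Hopf transform.* This applies to directed polymers and to the nonlinearity $|\nabla h|^2$. Diffusivity is due to Imbrie–Spencer [12], Bolthausen [2] and Comets–Yoshida [8]. For stationary solutions see Kifer [14] and Hurth–Khanin–Navarro Lameda [11]. The Edwards–Wilkinson limit was proved by Magnen–Unterberger [18] and Dunlap–Gu–Ryzhik–Zeitouni [10]. It was extended to the whole $L^2$ regime by Lygkonis–Zygouras [17] and Cosco–Nakajima–Nakashima [9].

*An explicit invariant measure.* Chang–Landim–Olla [6] treat asymmetric exclusion, and Cannizzaro–Gubinelli–Toninelli [4] treat the stochastic Burgers equation. The latter list models with a non-explicit invariant measure among their open problems.

Unterberger [20] set out the prediction for general convex isotropic nonlinearities and proved preliminary PDE estimates. For general convex Hamiltonians, Bakhtin and Khanin [1] conjectured the one force, one solution principle, and diffusivity at weak forcing in $d\ge3$. For general monotone lattice rules, the best bounds I know are Chatterjee's [7]: the variance is $O(t)$, and $O(t/\log t)$ in a number of models.

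The theorem proves the weak-coupling prediction for the whole class (1.1), using neither structure. Parts 2 and 3 are lattice, weak-noise versions of the Bakhtin–Khanin conjectures, and they do not require convexity.

We do not treat continuum equations, and the basin of attraction in part 2 is smaller than the sublinear class conjectured in [1]. For the polymer itself, the cited results cover a larger range of $\varepsilon$.

### 1.3 Method

Kupiainen [15] studies a stochastic PDE through its effective equations on successive scales. A few parameters are tracked, and everything else contracts on a set of noises whose complement has polynomially small probability. We use this idea at large scales. The effective equation at time scale $s$ is the $s$-step solution map. We show that it is close to a heat flow whose drift and diffusivity converge as $s\to\infty$.

In [15], bad noise is removed by shortening the time interval. Here it occurs on every scale, and we must show that its effect dies out. This is done in Proposition 3, the main new step. We write the noise as a good noise plus a small $\ell^2$ perturbation. The large values of the perturbation lie in short time intervals, which are controlled by smaller scales. Transience makes the interaction between these intervals small.

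Comparison with a nearby good noise comes from an argument of Talagrand, used for polymers in [5]. The induction on transition kernels is in the spirit of [3, 19]. Lemma 1 is a discrete form of the classical comparison with Cole–Hopf solutions (see [20]), applied around a random solution.

**Conventions.** By rescaling $h$ we assume $\Lambda=1$, and we take $\varepsilon\le1$. The norm $|x|$ is the sup norm. Let $\pi=\nabla G(0)$. It is a probability vector on $A$, with mean $v_0$ and covariance $\Sigma_0>0$. Constants $c>0$ depend only on $\pi$. Constants $C$ never depend on $\varepsilon$, on the time horizon or on the scale.

We use three standard Gaussian inequalities (see [16]). For a set $\mathcal A$ and Lipschitz functions $F,F'$ of $\xi$,
$$
\mathbb P(\operatorname{dist}_{\ell^2}(\xi,\mathcal A)\ge r)\le e^{-r^2/4}/\mathbb P(\mathcal A),\tag{1.3}
$$
$$
|\operatorname{Cov}(F,F')|\le\sum_i\|\partial_iF\|_{L^2}\|\partial_iF'\|_{L^2},\qquad \|F-\mathbb EF\|_{L^4}^2\le C\sum_i\|\partial_iF\|_{L^4}^2.\tag{1.4}
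$$

## 2. Comparison with the linearized equation

**Lemma 1.** *For all $u,w\in\mathbb R^A$, we have $e^{\pm(G(u+w)-G(u))}\le\sum_a\partial_aG(u)\,e^{\pm w_a}$.*

*Proof.* Put $z_a=e^{(1-s)w_a}$ and $\Psi(s)=e^{G}\sum_a z_a\,\partial_aG$, with $G$ and its derivatives evaluated at $u+sw$. Since $\sum_a\partial_aG=1$, the rows of the Hessian sum to zero. Hence, for $0\le s\le1$,
$$
e^{-G}\Psi'=-\tfrac12\sum_{a\ne b}(\partial_aG\,\partial_bG+\partial_a\partial_bG)(w_a-w_b)(z_a-z_b)\le0 .
$$
The inequality $\Psi(1)\le\Psi(0)$ is the claim with the plus sign. For the minus sign, apply it to $-G(-u)$, which also satisfies (1.1). ∎

Let $g$ be a solution. Write $P_{t,x}$ and $E_{t,x}$ for the law and expectation of its backward chain, and put $p_{t,u}(x,y)=P_{t,x}(X_u=y)$. For $g=h^s$ we write $p^s$. As in [7], the chain rule gives
$$
\partial h^s_t(x)/\partial\xi_u(y)=\varepsilon\chi'(\xi_u(y))\,p^s_{t,u}(x,y),\qquad s<u\le t.\tag{2.1}
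$$

Suppose $g+w$ solves (1.2) with an additional forcing $V$. Lemma 1 and optional stopping show that, for every bounded backward stopping time $\tau$,
$$
e^{\pm w_t(x)}\le E_{t,x}\exp\Big(\pm w_\tau(X_\tau)\pm\sum_{\tau<r\le t}V_r(X_r)\Big).\tag{2.2}
$$

Call a function $w$ *tame* if $e^{\pm w_t(x)}\le E_{t,x}e^{\pm w_{t-1}(X_{t-1})}$ for all $t,x$ and both signs. The difference between $g$ and another solution with the same forcing is tame. So is $w_t=p_{t,u}f$, by Jensen's inequality. Tame functions obey the *maximum principle*: $w_t(x)$ lies between the minimum and maximum of $w_u$ on $\{|y-x|\le t-u\}$.

If $V=0$ and $w_u=\lambda f$ with $|f|\le1$, then (2.2) and Hoeffding's lemma give
$$
|w_t-\lambda\,p_{t,u}f|\le\lambda^2/2.\tag{2.3}
$$
Now let $g'$ be a second solution with the same forcing and with kernel $p'$. Let $\omega$ be the oscillation of $g'_u-g_u$ on $\{|y-x|\le t-u\}$. By the maximum principle, the responses of $g_t(x)$ and $g'_t(x)$ to the perturbation $\lambda f$ differ by at most $\omega$. Taking $\lambda=\sqrt\omega$ in (2.3) gives
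$$
\|p_{t,u}(x,\cdot)-p'_{t,u}(x,\cdot)\|_1\le2\sqrt\omega.\tag{2.4}
$$

## 3. Regular chains

For probability measures on $\mathbb R^d$ define
$$
\mathsf d_s(\mu,\mu')=\sup\{|\mu(f)-\mu'(f)|:\ |f|\le1,\ \operatorname{Lip}f\le s^{-1/2}\}.
$$
Fix $v$ with $|v|\le1$, and put $\gamma_s=\mathcal N(sv,s\Sigma_0)$. A backward chain is *regular at $(t,x)$ on scale $s$* if

* **(R1)** $\mathsf d_s(p_{t,t-s}(x,\cdot),\,x+\gamma_s)\le\delta$;
* **(R2)** $\|p_{t,t-s}(x,\cdot)-p_{t,t-s}(x',\cdot)\|_1\le1/8$ whenever $|x'-x|\le c_0\sqrt s$.

A *cone* is a set $Q=\{(t,x):t_-\le t\le t_+,\ |x|\le R-t\}$ with integer parameters. A chain started in $Q$ stays in $Q$ until time $t_-$. The chain is *$\ell$-regular on $Q$* if it is regular at every $(t,x)\in Q$ on every scale in $[\ell,t-t_-]$.

**Lemma 2.** *There are $c_0\in(0,1)$ and $\alpha\in(0,10^{-3}]$, depending only on $\pi$, such that for each $\iota\in(0,1/10]$ the following holds for $\delta$ small enough and $\ell$ large enough. Let the chain be $\ell$-regular on $Q$, let $(t,x),(t,x')\in Q$, and let $\ell^2\le s\le t-t_-$. Then:*

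*(a) $P_{t,x}(\max_{r\le s}|X_{t-r}-x-rv|>\lambda\sqrt s)\le Ce^{-c\lambda}$ for all $\lambda>0$.*

*(b) $\max_yp_{t,t-s}(x,y)\le C_\iota(\ell^2/s)^{d/2-\iota}$.*

*(c) If $|x-x'|\le c_0\sqrt s$, then $\|p_{t,t-s}(x,\cdot)-p_{t,t-s}(x',\cdot)\|_1\le1/16$.*

*(d) Let $w$ be tame after time $t-s$, with oscillation at most $\omega$ on the time $t-s$ section of $Q$. If $\ell^2\le r\le s$ and $|x-x'|\le\sqrt r$, then*
$$|w_t(x)-w_t(x')|\le Ce^{\omega}(r/s)^\alpha .$$
*In particular, $\|p_{t,t-s}(x,\cdot)-p_{t,t-s}(x',\cdot)\|_1\le C(r/s)^\alpha$.*

*Proof.* In this proof $C$ depends only on $\pi$.

(a) Put $Z_r=X_{t-r}-x-rv$. There is $B=B(\pi)$ such that $P(|Z_r|>B\sqrt s)\le1/4$ for all $r\le s$ and all starting points in $Q$ for which $Z_r$ is defined. For $r<\ell$ this holds because $|Z_r|\le2\sqrt s$. For $r\ge\ell$ it follows from (R1) with $\delta\le1/8$.

Ottaviani's argument, which stops the chain when $|Z_r|$ first exceeds $2B\sqrt s$, gives $\frac34P(\max|Z_r|>2B\sqrt s)\le\frac14$. By the strong Markov property, $P(\max|Z_r|>k(2B\sqrt s+2))\le3^{-k}$.

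(b) Fix $y$, put $u=t-s$ and $\Phi(z)=(1+|z|)^{-d-1}$, and let $M$ be a large integer. We show by induction on $k$ that, for $r=M^k\lceil\ell^2\rceil$ and $(u+r,x)\in Q$,
$$
p_{u+r,u}(x,y)\le CM^{-k(d/2-\iota)}\,\Phi\big((x+rv-y)/\sqrt r\big).
$$
The case $k=0$ follows from (a). For the step, start the chain at $(u+Mr,x)$, and put $z=(x+Mrv-y)/\sqrt{Mr}$ and $Z=X_{u+r}-x-(M-1)rv$. It suffices to prove
$$
E\,\Phi(\sqrt Mz+Z/\sqrt r)\le C(\log M)^{d+1}M^{-d/2}\Phi(z)\tag{3.1}
$$
and to choose $M$ with $C(\log M)^{d+1}\le M^\iota$.

By (R1), the left side of (3.1) is at most $CM^{-d/2}+C\sqrt M\delta$. For small $\delta$ this proves (3.1) when $|z|\le C_1\log M$. By (a), the left side is also at most $\Phi(\sqrt Mz/2)+Ce^{-c|z|}$. For $C_1=C_1(\pi)$ large this proves (3.1) when $|z|>C_1\log M$. Intermediate values of $s$ follow from the maximum principle.

(c) Write $p_{t,t-s}=p_3p_2p_1$, where each factor covers a time at least $s/4$. Let $|f|\le1$, and define on $\mathbb R^d$
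$$f_1=1\wedge\min_y\big[p_1f(y)+4|\cdot-y|/(c_0\sqrt s)\big],$$
where $y$ runs over the relevant section of $Q$. By (R2), on that section $p_1f=f_1+e_1$ with $|e_1|\le1/8$. In the same way $p_2e_1=f_2+e_2$ with $|e_2|\le1/64$. Both $f_i$ are bounded by $1$ and are $4/(c_0\sqrt s)$-Lipschitz.

Use (R1) three times to replace the kernels in $p_3p_2f_1+p_3f_2$ by Gaussians. The error is at most $12\delta/c_0$, and the resulting function is $C/\sqrt s$-Lipschitz. Thus
$$|p_{t,t-s}f(x)-p_{t,t-s}f(x')|\le Cc_0+24\delta/c_0+1/32 .$$
Choose $c_0$ small and then $\delta$ small. By the local central limit theorem, we may also require of $c_0$ that the random walk with step law $\pi$ satisfies the bound in (c) for all large $s$.

(d) This is a De Giorgi iteration. Let $M=M(\pi)$ be a new large constant, and put $r_k=\lfloor sM^{-k}\rfloor$, $t_k=t-r_k$ and $R_{k+1}=c_0\sqrt{r_k}/4$. Let $D_0$ be the part of $Q$ with times in $[t-s,t]$. For $k\ge1$ let
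$$
D_k=\{(t',y)\in Q:\ t_k\le t'\le t,\ |y-x-(t-t')v|\le R_k\}.
$$
Set $\omega_0=\omega$, $m_k=\min(\omega_k,1)$ and $\omega_{k+1}=\omega_k-m_k/20$. As long as $r_k\ge r$, we construct nested intervals $I_k$ of length $\omega_k$ containing $w(D_k)$. The maximum principle gives $I_0$.

Suppose $I_0,\dots,I_k$ are given. Let $x_*$ be a lattice point nearest to $x+r_{k+1}v$. By the symmetry $w\to-w$, we may assume that the event
$$\mathcal E=\{w_{t_k}(X_{t_k})\le\text{midpoint of }I_k\}$$
has probability at least $1/2$ from $(t_{k+1},x_*)$. By (R2), it has probability at least $3/8$ from every point at time $t_{k+1}$ within $2R_{k+1}+1$ of $x_*$. By (a), with $M$ large, it then has probability at least $1/4$ from every $(t',y)\in D_{k+1}$.

Also by (a), for $j<k$ the probability that $(t_k,X_{t_k})\notin D_{j+1}$ is at most $C\exp(-cM^{(k-j)/2})$. The recursion for $\omega_k$ gives $e^{\omega_j-\omega_k}-1\le2^{k-j}m_k$. Hence, for $M$ large,
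$$
e^{w_{t'}(y)-\max I_k}\le1-\tfrac14(1-e^{-\omega_k/2})+Cm_k\sum_{i\ge1}2^ie^{-cM^{i/2}}\le1-m_k/20 .
$$
We obtain $I_{k+1}$ by lowering the upper endpoint of $I_k$ by $m_k/20$.

The recursion implies $\omega_k\le e^{\omega-k/20}$. Take the largest $k$ with $r_k\ge r$. Then $(t,x),(t,x')\in D_k$, and the claim follows with $\alpha=\min(10^{-3},1/(20\log M))$. ∎

We fix the remaining constants in this order:

* $\beta=\alpha/10$;
* a small $\iota=\iota(\pi)$, as required in Sections 6 and 7, and then $\delta$ from Lemma 2;
* $s_0$ such that, for $s\ge s_0$, the walk with step law $\pi$ satisfies (R1) with $v=v_0$ and bound $\delta/4$, and (R2) with bound $1/16$;
* $D\ge\max(2000(d+6),15d/\iota)$ and $K\ge\max(10^4D,10(d+2)/\beta)$.

## 4. Large fields

For an integer $n$ put $m=n^{1/100}$, $\ell=m^{1/20}$ and $Q_n=\{0\le t\le n,\ |x|\le3n-t\}$. The *good set* $\mathcal G_n$ consists of the noises such that, for every $s\in[0,n]$, on the cone $Q_n\cap\{t\ge s\}$,

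* the chain of $h^s$ is $\ell$-regular, and
* $|\bar h^s|\le\beta\log n$.

A *string* is a sequence $(a_i,t_i,x_i)_{1\le i\le k}$ with $(t_i,x_i)\in Q_n$, $0\le a_i<t_i\le a_i+m^{14}$ and $t_{i+1}\le a_i$. Define
$$
Y(\xi)=\max_{\text{strings}}\ m^{-(k-1)}\prod_{i=1}^k\exp|\bar h^{a_i}_{t_i}(x_i)| .
$$
For a fixed string the factors are independent, and they involve only the much shorter time scale $m^{14}=n^{0.14}$.

**Proposition 3.** *Let $n$ be large, $\xi'\in\mathcal G_n$ and $\|\xi-\xi'\|_{\ell^2}\le m^{1/16}$. Then*
$$\exp|\bar h_n(0;\xi)|\le3n^{4\beta}Y(\xi).\tag{4.1}$$
*If also $Y(\xi)\le\sqrt m$, then replacing $\xi$ by $\xi'$ changes each of the following by at most $n^{-2\beta}$:*

*(a) the number $h^0_n(0)-h^s_n(0)$, for $0\le s\le n/2$;*

*(b) the measure $p^0_{n,u}(x,\cdot)$, in $\ell^1$ norm, for $|x|\le n$ and $0\le u\le n-\sqrt n$.*

*Proof.* Put $V=\varepsilon(\chi(\xi)-\chi(\xi'))$, so that $\|V\|_2\le m^{1/16}$. Call a point of $Q_n$ *large* if $|V|>m^{-2}$ there. There are at most $m^5$ large points. Call a time $a$ *clean* if no large point has its time in $(a-m^8,a]$. Every time interval of length $m^{14}$ contains a clean time.

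Fix $s$, put $w=h^s(\xi)-h^s(\xi')$, and use the chain of $h^s(\xi')$, with kernel $p'$. By Lemma 2(b) and $d/2-\iota\ge1.4$,
$$
p'_{t,t-r}(x,y)\le r^{-5/4}\qquad\text{for }(t,x)\in Q_n,\ m\le r\le t-s.\tag{4.2}
$$

*Step 1: small values of $V$.* Let $S$ be the sum of $|V|$ over the points of the path that are not large. By (4.2) and Cauchy–Schwarz, from every starting point in $Q_n$,
$$
ES\le(m+1)m^{-2}+\Big(\sum_{r\ge m}r^{-5/4}\Big)^{1/2}\|V\|_2\le Cm^{-1/16}.
$$
Expand $e^{2S}=\prod(1+(e^{2|V|}-1))$ and use the Markov property, as in Khasminskii's lemma. This gives $Ee^{2S}\le1+Cm^{-1/16}$.

*Step 2: clean times.* Let $a$ be clean and $(a,y)\in Q_n$. Let $W(a)$ be the maximum of $e^{|w|}$ over large points with time in $(s,a]$, or $0$ if there are none. Apply (2.2), stopping at the first large point or at time $s$. By (4.2), a large point is hit with probability at most $m^5m^{-10}$. Cauchy–Schwarz gives
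$$
e^{|w_a(y)|}\le1+Cm^{-1/16}+m^{-2}W(a).\tag{4.3}
$$
This also holds for $a=s$, since $w_s=0$.

*Step 3: all times.* Let $(t,x)\in Q_n$ with $t>s$. Choose $a\in[s,t)$, clean or equal to $s$, with $t-a\le m^{14}$. For either noise, the maximum principle places $h^s_t(x)-h^a_t(x)$ between the extreme values of $h^s_a$ in $Q_n$. Since $\xi'$ is good,
$$
|w_t(x)|\le|\bar h^a_t(x;\xi)|+3\beta\log n+\max_{y:(a,y)\in Q_n}|w_a(y)| .
$$
Together with (4.3), this gives
$$
e^{|w_t(x)|}\le3n^{3\beta}\,e^{|\bar h^a_t(x;\xi)|}\,\max(1,m^{-2}W(a)).
$$
If $W(a)>m^2$, repeat the argument at a large point attaining $W(a)$. This produces a string. As $3n^{3\beta}\le m$, we obtain
$$
e^{|w|}\le3n^{3\beta}Y(\xi)\quad\text{on }Q_n\cap\{t\ge s\},
$$
and (4.1) follows.

*Step 4: proof of (a).* Assume $Y\le\sqrt m$, and fix a clean time $a\in[n-m^{14},n]$. For every $s\le a$ we now have $W(a)\le m^{3/2}$, so (4.3) gives $|w_a|\le Cm^{-1/16}$.

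For either noise, $(h^0-h^s)_n(0)$ lies between the extreme values of $(h^0-h^s)_a$ on $\{|y|\le m^{14}\}$. For $\xi'$, apply Lemma 2(d) with $\omega=2\beta\log n$ and $r=4m^{28}$. The oscillation on this ball is at most $Cn^{2\beta-0.72\alpha}$. Both errors are $o(n^{-2\beta})$.

*Step 5: proof of (b).* Take $s=0$, $|f|\le1$ and $\lambda=m^{-1/32}$. Add $\lambda f$ to $h^0(\xi)$ at time $u$, and let $w^f$ be the difference between the resulting solution and $h^0(\xi')$. Then $|w^f-w|\le\lambda$ everywhere. The argument of Step 2 gives
$$
e^{\pm w^f_a}\le p'_{a,u}e^{\pm\lambda f}+Cm^{-1/16},
$$
so $|w^f_a-\lambda p'_{a,u}f|\le C\lambda^2$. If $p$ is the kernel for $\xi$, then (2.3) gives $|w^f_a-w_a-\lambda p_{a,u}f|\le\lambda^2$. Therefore
$$\|p_{a,u}(y,\cdot)-p'_{a,u}(y,\cdot)\|_1\le Cm^{-1/32}\qquad\text{for all }(a,y)\in Q_n .$$

The measures $p_{n,u}(x,\cdot)$ and $p'_{n,u}(x,\cdot)$ are mixtures of $p_{a,u}(y,\cdot)$ and $p'_{a,u}(y,\cdot)$, respectively, over $|y-x|\le m^{14}$. Since $a-u\ge\sqrt n/2$, Lemma 2(d) shows that $p'_{a,u}(y,\cdot)$ varies by at most $Cn^{-0.22\alpha}$ over these $y$. Both errors are $o(n^{-2\beta})$, because $\beta=\alpha/10\le10^{-4}$. ∎

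## 5. Control of all scales

Let $\mu_s=\mathbb E\,p^0_{s,0}(0,\cdot)$, with mean $b_s$ and covariance $\Gamma_s$. These are the running parameters. Fix a horizon $T$, and use $v=b_T/T$ in the definition of regularity. Put $K_t=K(1+1/\log(t+2))$.

Let $\mathbf H(T,\varepsilon)$ be the statement that, for all $1\le t\le T$:

* **(H1)** $\|\exp|\bar h_t(0)|\,\|_{L^{K_t}}\le2t^{6\beta}$;
* **(H2)** $\mathbb P(|\bar h^0_t(0)-\bar h^s_t(0)|>t^{-\beta})\le t^{-8D}$ for $0\le s\le t/2$;
* **(H3)** $\mathbb P(\text{the chain of }h^0\text{ is not regular at }(t,0)\text{ on scale }s)\le s^{-D}$ for $s_0\le s\le t$.

**Proposition 4.** *There is $\varepsilon_0>0$ such that $\mathbf H(T,\varepsilon)$ holds for all $T$ and all $\varepsilon\le\varepsilon_0$.*

*Proof.* We find $\varepsilon_0$, independent of $T$, such that for $\varepsilon\le\varepsilon_0$ the statement $\mathbf H(T,\varepsilon)$ implies its *improved form*. In the improved form the three inequalities are strict, and the thresholds $t^{-\beta},\delta,1/8$ are replaced by $t^{-\beta}/2,\delta/2,1/10$.

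This suffices. For fixed $T$ there are finitely many conditions. The moments, the vector $v$ and the random variables involved are continuous in $\varepsilon$. The set of $\varepsilon\in[0,\varepsilon_0]$ where $\mathbf H$ holds is thus closed by Fatou's lemma and open by the improvement. It contains $0$ by the choice of $s_0$.

Assume $\mathbf H(T,\varepsilon)$. All times below are at most $T$, and translation invariance is used without comment.

**Step 1: the good set is likely.** Apply (H2) to the durations $\tau,2\tau,4\tau,\dots,t$. For $1\le\tau\le t$ we get
$$
\mathbb P\big(|\bar h^0_t(x)-\bar h^{t-\tau}_t(x)|>C\tau^{-\beta}\big)\le C\tau^{-8D}.\tag{5.1}
$$
By (2.4), for $1\le\tau\le u$,
$$
\mathbb P\Big(\max_{|x|\le s}\|p^0_{u+s,u}(x,\cdot)-p^{u-\tau}_{u+s,u}(x,\cdot)\|_1>C\tau^{-\beta/2}\Big)\le Cs^d\tau^{-8D}.\tag{5.2}
$$

By (H3), the first condition defining $\mathcal G_n$ fails with probability at most $Cn^{d+3-D/2000}$. For the second, use (5.1) to reduce every duration to at most $\lceil n^{1/20}\rceil$, and then use (H1). The failure probability is at most $Cn^{d+2}(n^{-0.4D}+n^{-0.7\beta K})$. Hence, for large $n$,
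$$\mathbb P(\mathcal G_n^c)\le n^{-2}.\tag{5.3}$$

**Step 2: improving (H1) for large $n$.** Put $q=K_n$. Each entry of a string has at most $n^{d+2}$ possible values. By independence and (H1),
$$
\mathbb EY^q\le\sum_{k\ge1}m^{-q(k-1)}\big(n^{d+2}(2n^{0.84\beta})^q\big)^k\le2n^{\beta q}.\tag{5.4}
$$
Let $\mathcal F=\{\operatorname{dist}(\xi,\mathcal G_n)\ge m^{1/16}\}$. By (4.1), the complement of $\mathcal F$ contributes at most $6n^{5\beta}$ to the norm in (H1).

On $\mathcal F$ we use a crude bound. Put $n'=\lfloor n/2\rfloor$, $q'=K_{n-n'}$ and
$$\Xi=|\bar h^{n'}_n(0)|+\max_{|y|\le n}|\bar h^0_{n'}(y)| .$$
The maximum principle gives $|\bar h_n(0)|\le\Xi+\mathbb E\Xi$. The two terms of $\Xi$ are independent, so (H1) gives $\|e^\Xi\|_{L^{q'}}\le n$. Thus $\|\exp|\bar h_n(0)|\,\|_{L^{q'}}\le n^2$.

We have $1/q-1/q'\ge1/(C\log^2n)$, and (1.3) gives $\mathbb P(\mathcal F)\le2\exp(-m^{1/8}/4)$. By Hölder's inequality, $\mathcal F$ contributes at most $1$. Finally, $6n^{5\beta}+1<2n^{6\beta}$ for large $n$.

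**Step 3: concentration, and improving (H2) for large $n$.** By (1.3) and (5.4):

> $(*)$ If $\mathcal A\subset\mathcal G_n$ and $\mathbb P(\mathcal A)\ge1/4$, then with probability at least $1-n^{-9D}$ there is $\xi'\in\mathcal A$ for which all hypotheses of Proposition 3 hold.

Let $F$ be either $h^0_n(0)-h^s_n(0)$ with $s\le n/2$, or $p^0_{n,0}(0,B)$ for a fixed set $B$. Apply $(*)$ to the two parts of $\mathcal G_n$ on which $F$ is at most, and at least, its median. This shows that $F$ is within $n^{-2\beta}$ of its median outside probability $2n^{-9D}$.

By (H1), $\operatorname{Var}F\le n$. The mean is therefore within $2n^{-2\beta}$ of the median, and
$$
\mathbb P(|F-\mathbb EF|>3n^{-2\beta})\le2n^{-9D}.\tag{5.5}
$$
This gives the improved (H2) for large $n$.

**Step 4: the effective kernel is almost deterministic.** Tile space by cubes of side $n^{1/2-\beta/2d}$. At most $Cn^\beta$ of them meet $\{|z-nv|\le n^{1/2+\beta/2d}\}$. The union of the others has $\mu_n$-mass at most $2n^{-2}$, by Lemma 2(a) and (5.3). Apply (5.5) to each of the former cubes and to this union. Outside probability $n^{-8D}$ we obtain
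$$\mathsf d_n(p^0_{n,0}(0,\cdot),\mu_n)\le Cn^{-\beta/2d}.$$

For general $s\le t$, put $u=t-s$ and $\tau=\lceil s^{1/4}\rceil$. Compare $p^0_{t,u+\tau}$ with $p^u_{t,u+\tau}$ by (5.2). The remaining $\tau$ steps change $\mathsf d_s$ by at most $2\tau/\sqrt s$. Thus
$$
\mathbb P\big(\mathsf d_s(p^0_{t,t-s}(x,\cdot),x+\mu_s)>Cs^{-c}\big)\le Cs^{d-2D}.\tag{5.6}
$$

**Step 5: the flow of the parameters.** Let $s=s_1+\dots+s_J$, and factor $p^0_{s,0}$ accordingly. Apply (5.6) at all $|x|\le s$ to each factor with $s_j\ge s^{1/4}$. Any other factor is trivially within $2s^{-1/4}$ of $x+\mu_{s_j}$ in $\mathsf d_s$. Convolution preserves the test functions defining $\mathsf d_s$. Telescoping and taking expectations gives
$$
\mathsf d_s(\mu_s,\mu_{s_1}*\dots*\mu_{s_J})\le CJs^{-c}.\tag{5.7}
$$
Lemma 2(a) and (5.3) give $\int|z-sv|^4d\mu_s\le Cs^2$. Test (5.7) against truncated linear and quadratic functions of $(z-sv)/\sqrt s$. For $s=s_1+s_2$ we obtain
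$$
|b_s-b_{s_1}-b_{s_2}|\le Cs^{1/2-c},\qquad|\Gamma_s-\Gamma_{s_1}-\Gamma_{s_2}|\le Cs^{1-c}.
$$

We use the following fact. If $|a_{s_1+s_2}-a_{s_1}-a_{s_2}|\le(s_1+s_2)^\nu$ with $0<\nu<1$, then $|a_s/s-a_t/t|\le C_\nu s^{\nu-1}$ for $s\le t$.

To prove it, subtract a linear function so that $a_t=0$, and let $a^*=\max_{s\le t}|a_s|$. For $s\le t/2$ we have $2|a_s|\le a^*+t^\nu$. For $t/2<s<t$ we have $|a_s|\le|a_{t-s}|+t^\nu$. Hence $a^*\le3t^\nu$. Now double $s$ until it lies in $[t/2,t]$, and sum the geometric series of errors.

Consequently, for $s\le t\le T$,
$$
|b_s/s-b_t/t|\le Cs^{-1/2-c},\qquad|\Gamma_s/s-\Gamma_t/t|\le Cs^{-c}.\tag{5.8}
$$

Next take nearly equal $s_j$ in (5.7). Mollify the test function at scale $J^{-1/6}\sqrt s$ and use Lindeberg replacement. The convolution is then within $CJ^{-1/6}$ of $\mathcal N(\sum b_{s_j},\sum\Gamma_{s_j})$. Choosing $J$ to be a small power of $s$ and using (5.8), we get
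$$
\mathsf d_s\big(\mu_s,\mathcal N(sv,s\Gamma_T/T)\big)\le Cs^{-c}.\tag{5.9}
$$

For fixed $s$, we have $b_s/s\to v_0$ and $\Gamma_s/s\to\Sigma_0$ as $\varepsilon\to0$. By (5.8),
$$
v\to v_0,\qquad\Gamma_T/T\to\Sigma_0\qquad(\varepsilon\to0),\tag{5.10}
$$
uniformly over the $T$ for which $\mathbf H(T,\varepsilon)$ holds.

**Step 6: improving (H3) for large $s$.** For large $s$ and small $\varepsilon$, (5.6), (5.9) and (5.10) give (R1) with bound $\delta/2$ outside probability $Cs^{d-2D}$.

For (R2), put $n=\min(t,s^2)$. If $t>s^2$, use (5.2) with $\tau=s^2-s$ to replace $h^0$ by $h^{t-n}$. It remains to consider $p^0_{n,n-s}$, where $s\ge\sqrt n$. For $\xi'\in\mathcal G_n$, Lemma 2(c) gives (R2) with bound $1/16$. By $(*)$ and Proposition 3(b), the original kernel satisfies (R2) with bound
$$1/16+2n^{-2\beta}+Cs^{-\beta/2}<1/10$$
outside probability $Cs^{d-8D}$. The total failure probability is less than $s^{-D}$.

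**Step 7: bounded scales.** The improved bounds now hold above a scale $n_0$ that does not depend on $T$ or $\varepsilon$. For $t\le n_0$, the improved (H1) and (H2) hold for small $\varepsilon$ by continuity.

By (5.1), $\bar h_t(x)\to0$ in probability as $\varepsilon\to0$, uniformly in $t$ and $T$: choose $\tau$ large first and then $\varepsilon$ small. The jump probabilities $\nabla G(\bar h_{t-1}(x+\cdot))$ therefore tend to $\pi$ in the same sense. For $s_0\le s\le n_0$, regularity involves boundedly many of them. The improved (H3) follows from (5.10) and the choice of $s_0$. ∎

## 6. Proof of parts 1–3

By (5.8), the limits $v=\lim b_T/T$ and $\Sigma=\lim\Gamma_T/T$ exist. By (5.10), $\Sigma$ is close to $\Sigma_0$, hence positive definite. By Fatou's lemma, (H3), and therefore (5.3), hold with this $v$.

From (5.6) and (5.9) we obtain $\kappa\in(0,\beta]$, depending only on $\pi$, such that for $r\le t-s$,
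$$
\mathbb P\big(\mathsf d_s(p^r_{t,t-s}(x,\cdot),\,x+\mathcal N(sv,s\Sigma))>Cs^{-\kappa}\big)\le Cs^{-2}.\tag{6.1}
$$
The Borel–Cantelli lemma gives part 3.

By (H3), the chain is $s^\iota$-regular on a given translate of $Q_s$ outside probability $Cs^{-12d}$. Lemma 2(a,b) then gives
$$
\|p^r_{t,t-s}(x,x+z)\|_{L^4}\le k_s(z):=Cs^{-\frac d2+(d+1)\iota}\mathbf 1_{|z-sv|\le s^{1/2+\iota}}+Cs^{-3d}\mathbf 1_{|z|\le s}.
$$
Put $k_0=\mathbf 1_{\{0\}}$. Write $s^{O(\iota)}$ for $Cs^{C'\iota}$, where $C'$ depends only on $d$. For $s\ge1$,
$$
\sum_zk_s\le s^{O(\iota)},\qquad\sum_z|z-sv|\,k_s\le s^{1/2+O(\iota)},\qquad\sum_zk_s^2\le s^{-d/2+O(\iota)}.\tag{6.2}
$$

By (1.4) and (2.1), $\operatorname{Var}h_t(0)\le\varepsilon^2\sum_{s,z}k_s(z)^2\le C\varepsilon^2$. Next use (5.1) and (H1) with $\tau=\min(t,\lceil e^y\rceil)$:
$$\mathbb P(|\bar h_t(0)|>y)\le Ce^{-8Dy}+Ce^{-(1-6\beta)Ky}.$$
This proves part 1.

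By (H2) and Borel–Cantelli, almost surely
$$|\bar h^{t-n}_t(x)-\bar h^{t-n'}_t(x)|\le n^{-\beta}$$
for all large $n$ and all $n'\in[n/2,n]$. So $H$ exists, and it is stationary by construction. Letting $s\to-\infty$ in
$$
\bar h^s_t(x)+\mathbb E[h^s_t(0)-h^s_{t-1}(0)]=G(\bar h^s_{t-1}(x+\cdot))+\varepsilon\zeta_t(x)
$$
shows that the expectation converges to a constant $\mathfrak c$, and that $H_t+\mathfrak ct$ solves (1.2).

Finally, fix $t$. By (5.3), almost surely the noise shifted to start at time $-n$ lies in $\mathcal G_{n+t}$ for all large $n$. Apply Lemma 2(d) to $w=g^{(n)}-h^{-n}$, with $\omega=\beta\log n$ and $r=\sqrt n$. It gives $|w_t(x)-w_t(0)|\le Cn^{\beta-\alpha/2}\to0$. This proves part 2. ∎

## 7. Proof of part 4

We show that the effective equation at a mesoscopic time step $s$ is the heat equation, driven by the independent fields $\bar h^{(j-1)s}_{js}$.

Fix $\theta$ and $\varphi$. Put $t=\lfloor\theta N\rfloor$, $\eta=\kappa/8$ and $L=\frac12\nabla\!\cdot\Sigma\nabla$. Let $s$ be any integer in $[N^{1-\eta},3N^{1-\eta}]$. Put $t_j=js$ and $J=\lfloor t/s\rfloor-1$. For $1\le j\le J$ define
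$$
\psi(x)=\varphi\Big(\frac{x+tv}{\sqrt N}\Big),\qquad\psi_j(x)=\big(e^{(t-t_j)L/N}\varphi\big)\Big(\frac{x+t_jv}{\sqrt N}\Big),
$$
$$
Z=\sum_x\psi(x)\bar h_t(x),\qquad Z_j=\sum_x\psi_j(x)\,\bar h^{t_{j-1}}_{t_j}(x).
$$
The $Z_j$ are independent and centred. Since $\eta$ and $\alpha$ do not depend on $\iota$, we may choose $\iota$ so that every exponent $O(\iota)$ below is less than $\eta\alpha/4$.

**Step 1: linearization.** We claim that
$$
\operatorname{Var}\Big(Z-\sum_jZ_j\Big)\le\varepsilon^2N^{1+d/2-\eta\alpha+O(\iota)}.\tag{7.1}
$$
View $\psi$ and $\psi_j$ as signed measures. Put $q_u=\psi\,p^0_{t,u}$. Put $q'_u=\psi_j\,p^{t_{j-1}}_{t_j,u}$ for $t_{j-1}<u\le t_j$, and $q'_u=0$ for $u>t_J$. By (1.4) and (2.1), the left side of (7.1) is at most $\varepsilon^2\sum_u\mathbb E\|q_u-q_u'\|_2^2$.

By (6.2) and the inequalities of Minkowski and Young, for $i=2,3$,
$$
\sum_y\big(\|q_u(y)\|_{L^4}^i+\|q'_u(y)\|_{L^4}^i\big)\le N^{d/2+O(\iota)}.\tag{7.2}
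$$
This handles the $O(N^{1-\eta})$ times $u$ that exceed $t_J$ or lie within $N^{1-2\eta}$ of a multiple of $s$. For the other times we prove
$$
\mathbb E\|q_u-q'_u\|_1\le CN^{d/2-2\eta\alpha}.\tag{7.3}
$$
Then (7.1) follows from (7.2) and $\mathbb E\|f\|_2^2\le(\mathbb E\|f\|_1\,\mathbb E\|f\|_3^3)^{1/2}$.

Let $u\in(t_{j-1},t_j]$ be such a time, and put $p=p^0_{t_j,u}$. Let $B$ be averaging over the lattice cube of radius $R=\lfloor N^{1/2-2\eta}\rfloor$. Then
$$
q_u-q'_u=\psi_j\big(p-p^{t_{j-1}}_{t_j,u}\big)+(q_{t_j}-\psi_j)(p-Bp)+(q_{t_j}-\psi_j)Bp .
$$
The first term satisfies the bound (7.3) by (5.2).

For the second term, Lemma 2(d) gives $\|(p-Bp)(x,\cdot)\|_1\le CN^{-2\eta\alpha}$ on $\mathcal G_t$, both at $x=0$ and throughout the support of $q_{t_j}$. With (5.3), and translation invariance for the $\psi_j$ part, this gives (7.3) again.

For the third term, let $|f|\le1$. Then $Bf$ extends to a function $F$ on $\mathbb R^d$ with $|F|\le1$ and $\operatorname{Lip}F\le C/R$. Let $\gamma=\mathcal N((t-t_j)v,(t-t_j)\Sigma)$. By the definition of $\psi_j$,
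$$\iint\psi(x)F(x+z)\,\gamma(dz)\,dx=\int\psi_jF .$$
Comparing sums with integrals, we get, uniformly in $f$,
$$
|(q_{t_j}-\psi_j)(Bf)|\le CN^{2\eta}\sum_x|\psi(x)|\,\mathsf d_{t-t_j}\big(p^0_{t,t_j}(x,\cdot),x+\gamma\big)+CN^{d/2}/R .
$$
By (6.1) and $t-t_j\ge\sqrt N$, the right side has expectation at most $CN^{d/2-2\eta}$. This proves (7.3), and hence (7.1).

**Step 2: the effective noise strength.** Put $C_s(z)=\operatorname{Cov}(h_s(0),h_s(z))$ and $\sigma_s^2=s^{-1}\sum_zC_s(z)$. By (1.4),
$$|C_s(z)|\le\varepsilon^2\sum_{r<s}\sum_yk_r(y)k_r(y-z).$$
So (6.2) gives $\sum|C_s(z)|\le\varepsilon^2s^{1+O(\iota)}$ and $\sum|z||C_s(z)|\le\varepsilon^2s^{3/2+O(\iota)}$. Moreover,
$$\Big|\sum_x\psi_j(x)\big(\psi_j(x+z)-\psi_j(x)\big)\Big|\le C|z|N^{(d-1)/2}.$$
It follows that
$$
\operatorname{Var}Z_j=s\sigma_s^2\sum_x\psi_j(x)^2+O\big(\varepsilon^2sN^{d/2-\eta/2+O(\iota)}\big).
$$
Sum over $j$, replace Riemann sums by integrals, and use (7.1):
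$$
N^{-1-d/2}\operatorname{Var}Z=\sigma_s^2\int_0^\theta\|e^{rL}\varphi\|_{L^2(\mathbb R^d)}^2\,dr+O(\varepsilon^2N^{-\eta\alpha/4}).\tag{7.4}
$$

The left side does not depend on $s$. Any large $s\le s'\le2s$ are both admissible for $N=\lfloor s^{1/(1-\eta)}\rfloor$. Taking one fixed $\varphi\ne0$, we deduce $|\sigma_s^2-\sigma_{s'}^2|\le C\varepsilon^2s^{-\eta\alpha/4}$. Thus $\sigma^2=\lim\sigma_s^2$ exists, and
$$|\sigma^2-\sigma_s^2|\le C\varepsilon^2s^{-\eta\alpha/4},$$
with $C$ independent of $\varepsilon$.

For fixed $s$, as $\varepsilon\to0$, the field $\bar h_s/\varepsilon$ converges pointwise in $L^2$ to the solution of the linear equation with kernel $\pi$ and noise $\zeta-\mathbb E\zeta$. Hence $\sigma_s^2/\varepsilon^2\to\operatorname{Var}\zeta$. It follows that $\sigma^2/\varepsilon^2\to\operatorname{Var}\zeta>0$. After decreasing $\varepsilon_0$, we have $\sigma>0$.

**Step 3: Gaussianity.** By (1.4) and (7.2), $\|Z_j\|_{L^4}^2\le sN^{d/2+O(\iota)}$. Therefore
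$$N^{-d-2}\sum_j\mathbb EZ_j^4\le N^{-\eta+O(\iota)}\to0 .$$
Lyapunov's theorem, (7.1) and (7.4) show that $N^{-(d+2)/4}Z$ converges to a centred Gaussian with variance $\sigma^2\int_0^\theta\|e^{rL}\varphi\|_{L^2}^2dr$.

For a linear combination over finitely many pairs $(\theta_i,\varphi_i)$ with coefficients $\lambda_i$, use the same $s$ and add the corresponding $\psi_j$. The same computation gives a centred Gaussian limit with variance
$$
\sigma^2\int_0^\infty\Big\|\sum_i\lambda_i\mathbf 1_{r<\theta_i}\,e^{(\theta_i-r)L}\varphi_i\Big\|_{L^2}^2\,dr .
$$
This is the law of $\sum_i\lambda_i\langle U_{\theta_i},\varphi_i\rangle$. The Cramér–Wold theorem completes the proof. ∎
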